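# Resolution of Quasi-Excellent Threefolds by Weighted Blowing Ups.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cossart and Piltant proved that reduced quasi-excellent schemes of dimension three have a resolution of singularities, in every characteristic. This article gives a short proof, which also yields a projective morphism. Along a valuation of rank one, weighted blowing ups reduce the wildly ramified case to a statement about polynomials in two variables modulo $p$-th powers. That statement is proved by counting degrees.

**Contents.** 1. Introduction. 2. Charts, germs and their invariants. 3. Weighted blowing ups. 4. From charts to Resolution. 5. Proof of the Termination Theorem.

## 1. Introduction.

Grothendieck asked whether every reduced quasi-excellent scheme has a resolution of singularities [EGA, 7.9.6]. Hironaka's work [H1] concerns residue characteristic zero. In dimension two the answer is positive in all characteristics; see [CJS]. In dimension three, Abhyankar treated varieties over algebraically closed fields of characteristic $p>5$ [Ab2], and Cutkosky shortened his proof [Cu]. Cossart and Piltant removed the restriction on $p$ in [CP1], [CP2], and settled the general three-dimensional case in [CP3]. I know of no other proof of their theorem. It is proved here in the following form.

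**Theorem 1.1.** *Let $X$ be a reduced, separated, quasi-excellent Noetherian scheme with $\dim X\le 3$. There is a projective birational morphism $\pi:X'\to X$ such that:*

1. *$X'$ is regular;*
2. *$\pi$ is an isomorphism over $\operatorname{Reg}X$;*
3. *$\pi^{-1}(\operatorname{Sing}X)$ is a strict normal crossings divisor.*

In [CP3, Theorem 1.1] the morphism is proper, and projective over the members of a given finite affine covering. That statement is contained in Theorem 1.1. The main step is local.

**Theorem 1.2.** *Let $A$ be a complete Noetherian local domain of dimension three. Let $v$ be a rank one valuation of its fraction field which dominates $A$, with algebraic residue extension. Then some finitely generated $A$-subalgebra of the valuation ring is regular at the center of $v$.*

Ramification theory reduces this to Artin–Schreier and Kummer coverings of a regular threefold. Restricted to a suitable exceptional stratum, their equations become
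$$W^p+g(y,z)=0 .$$
I keep track only of this germ $g$, modulo $p$-th powers. Its Newton polygon determines the ratio of the weights of $y$ and $z$. Their size relative to the exceptional variables is then taken as large as the equations and the valuation allow. After the weighted blowing up, the new germ is a *polynomial* whose terms of highest weight are the old initial form. Its degrees therefore bound the new singularity.

This replaces the theory of permissible centers and the case analysis in [CP3, chapters 3 and 5–9], as well as the separate treatment of multiplicities less than $p$. The weighted blowing ups are not Hironaka-permissible, so the auxiliary result of [CP3] on uniformization by permissible blowing ups is not reproved.

Several ideas are borrowed.

- The passage through valuations is Zariski's [Za], and the use of ramification theory is Abhyankar's [Ab1]. The approximation argument of Lemma 4.12 is a variant of one in [CP1].
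- The polygon is Hironaka's [H2]. The invariant $\omega$ comes from [Co1], [CP2], [CP3]. The three types of germ in 2.3 are two-variable analogues of the monic forms of [CP3]. The integer $\beta$ and the threshold $1/\omega$ in 5.3 have counterparts in chapter 7 of that paper.
- Weighted blowing ups were used for resolution in [Pa], [MP], [ATW]. Their description by graded rings follows [Wl], and [AQS] uses it for plane curves in every characteristic. Wewers [We] maximizes a weight in a similar way for a cusp in a special fiber.
- Patching follows [Za], [Co2], [Cu], and the reduction to complete rings follows [Te]. The argument for projectivity is close to [KW].

No statement of [CP1], [CP2] or [CP3] is used. The resolution theorems taken as input concern surfaces. They are stated at the beginning of chapter 4, together with the reduction to rank one.

### 1.1. Plan of the proof of Theorem 1.1.

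Chapter 2 introduces charts and germs, and states the Termination Theorem 2.5. Chapter 3 uses it to construct charts for elementary abelian $p$-extensions. These charts are stable under a given finite group, which is needed for descent through tame extensions. Chapter 4 deduces Theorems 1.2 and 1.1. Chapter 5 proves the Termination Theorem and depends only on chapter 2.

## 2. Charts, germs and their invariants.

### 2.1. Graded rings.

Rings will be graded by subgroups of $\mathbb R$. The word *grade* refers to this grading, and *degree* refers to polynomials. All elements chosen in a graded ring are homogeneous, with grades that make the formulas homogeneous. Localization at a homogeneous prime inverts only homogeneous elements, unless it is called ordinary.

A ring is *graded-local* if it has a unique maximal homogeneous ideal $\mathfrak m$. Its residue ring $F$ is a *graded field*: nonzero homogeneous elements are invertible. The rings $F$ below are Laurent polynomial rings over fields. Linear algebra, Euclidean division and Nakayama's lemma hold as usual for homogeneous elements.

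A Noetherian graded-local ring is *regular of dimension $e$* if its ordinary localization at $\mathfrak m$ is so. It is then a normal domain, and $\mathfrak m$ is generated by $e$ elements, called parameters.

Every homogeneous element is a finite sum of distinct monomials in the parameters, with unit coefficients. To see this, expand modulo all powers of $\mathfrak m$; the ideal generated by the monomials that occur contains the element, by Krull's theorem. Given positive weights for the parameters, the least weight in such a sum defines the *monomial valuation*. Its associated graded ring is a polynomial ring over $F$.

### 2.2. Charts.

Fix $A$ and $v$ as in Theorem 1.2, and extend $v$ to an algebraic closure. The value group $\Gamma\subset\mathbb R$ is a $\mathbb Q$-vector space of dimension $r\in\{1,2,3\}$, by Abhyankar's inequality. Put $d=3-r$.

Let $K$ be a finite extension of $\operatorname{Frac}A$. A *local model* of $K$ is the localization, at the center of $v$, of a finitely generated $A$-algebra with fraction field $K$ on which $v\ge0$. It has dimension three, by the dimension formula. Call $K$ *uniformizable* if it has a regular local model.

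Grade the group algebra $K[T^\Gamma]$ by the exponent of $T$, and put $v(aT^\gamma)=v(a)+\gamma$. A *graded model* $S$ of $K$ is obtained by adjoining to $A$ finitely many homogeneous elements of value $\ge0$, then inverting all homogeneous elements of value $0$. Its part of grade zero is required to have fraction field $K$.

Such a ring is graded-local, and $F_S=S/\mathfrak m_S$ embeds in the associated graded ring $\operatorname{gr}K$ of $v$. Since $S/\mathfrak m_S^k$ has finite graded length,
$$v\text{ takes finitely many values on }S\text{ below any given bound.}\tag{2.1}$$

**Definition 2.1 (Chart).** A *chart* is a graded model $S$, with a basis $\gamma_1,\dots,\gamma_r>0$ of $\Gamma$, such that:

- the grades of $S$ lie in $\Lambda=\sum\mathbb Z\gamma_i$;
- $\mathfrak m_S$ is generated by the elements $x_i=T^{\gamma_i}$ and $d$ others.

Put $\Lambda_+=\sum\mathbb N\gamma_i$. The *stratum* of the chart is $S/(x)$.

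If the grades of $F_S$ form a group of rank $r'$, the dimension formula gives $\operatorname{ht}\mathfrak m_S=3+r-r'\ge3$. Hence a chart is regular of dimension three, and its stratum is regular of dimension $d$. Also $r'=r$, so $\operatorname{gr}K$ is integral over $F_S$.

Given finitely many nonnegative elements of $\Gamma$, there is a positive basis $\gamma'$ whose $\mathbb N$-span contains them and $\Lambda_+$. Indeed, enclose these elements in a rational simplicial cone within the positive half-space, and divide its generators by a suitable integer. Adjoin the $T^{\gamma'_i}$ to $S$ and localize. The quotient by the $T^{\gamma_i'}$ is a quotient of $S/(x)$. So the new ring is a chart, and by dimension it has the same stratum. This operation is called *refining* $S$.

### 2.3. Germs.

Let $O$ be an excellent regular graded-local ring of characteristic $p>0$ and dimension $d\le2$, with residue ring $F$. Powers of vectors are taken componentwise, and the order of a vector is the least order of a component. Different components may have different grades. Write $g\equiv g'$ if $g-g'$ is a $p$-th power.

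A *germ* is a vector $g\in O^n$ with $g\not\equiv0$, considered up to $\equiv$. By excellence and normality, $g$ is not a $p$-th power in the completion. So its representatives have a largest order $\epsilon$. The initial form $G\in F[Y,Z]^n$ of a representative of order $\epsilon$ is well defined up to $\equiv$, and $G\not\equiv0$. Omit $Y$ if $d=1$, and both variables if $d=0$.

**Definition 2.2 (Differential order).** Put $\omega=\epsilon$ if $G\in F[Y^p,Z^p]^n$, and $\omega=\epsilon-1$ otherwise.

For every derivation $D$ of $O$,
$$\operatorname{ord}Dg\ge\omega.\tag{2.2}$$
If $\omega=0$, some component $g_i$ of a suitable representative is a parameter, or has residue outside $F^p$. In either case $O[W]/(W^p+g_i)$ is regular.

Suppose that $d=2$ and $\omega\ge1$. The *type* of $g$ and a pair $(a,b)$ with $a+b=\epsilon$ are defined as follows. Here $c$ denotes a constant vector and $\ell$ a linear form.

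| Type | Condition | $(a,b)$ |
|---|---|---|
| I | $\epsilon=\omega+1$, and not of type II | $(0,\omega+1)$ |
| II | $\epsilon=\omega+1$, $p$ divides $\omega$, and $G$ is not of the form $c\ell^\epsilon$ | $(1,\omega)$ |
| III | $\epsilon=\omega$ (so $p$ divides $\omega$) | $(0,\omega)$ |

In every case $b\ge2$.

**Definition 2.3 (Slope).** The slope $\delta(g)$ is the supremum of the $\delta\ge1$ for which some representative and some parameters $(y,z)$ satisfy
$$w(g)\ge N:=a+b\delta,$$
where $w$ is the monomial valuation with weights $(1,\delta)$.

For fixed choices, the best $\delta$ is the minimum of $(i-a)/(b-j)$ over the monomials $y^iz^j$ of $g$ with $j<b$. So a finite slope is attained and lies in $\frac1{b!}\mathbb Z$.

A *preparation* of $g$ is a choice of such data, with $\delta=\delta(g)$ if the slope is finite, and with any rational $\delta\ge p$ otherwise. Let $g_0$ be the initial form of $g$ for $w$. If $\delta=1$, then $g_0=G$. If $\delta>1$, then $G=cY^aZ^b$, plus possibly a term $c'Z^{b+1}$ in type II, and
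$$g_0=cY^aZ^b+(\text{terms of lower degree in }Z),\qquad cY^aZ^b\not\equiv0.\tag{2.3}$$
If the slope is finite, then
$$g_0\not\equiv cY^a(Z-sY^\delta)^b\quad\text{for all }c,s,\tag{2.4}$$
where $s=0$ if $\delta\notin\mathbb N$. Otherwise, replacing $z$ by $z-sy^\delta$ and changing the representative would increase $\delta$.

If $d=1$, a preparation consists of a parameter $z$ and a representative of order $\epsilon$. In that case put $\delta=1$, $a=0$, $N=b=\epsilon$ and $g_0=G$.

### 2.4. Successors, Termination Theorem.

**Definition 2.4 (Successor).** A *successor* of a prepared germ is the germ in $F[Y,Z]_P$ of a polynomial vector
$$f=g_0+(\text{terms of weight}<N).$$
Here $P$ is a homogeneous prime with $F[Y,Z]/P$ finite over $F$. If $d=2$ and $\delta(g)=\infty$, it is required that $Y\in P$.

The successor is *trivial* if
$$P=(Y-\alpha,\,Z-\phi(Y)),\qquad \deg\phi<\delta,\qquad f\equiv g_0(Y-\alpha,\,Z-\phi(Y))$$
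for some $\alpha\in F$ and $\phi\in F[Y]$.

**Theorem 2.5 (Termination Theorem).** *There is no infinite sequence of germs with $\omega\ge1$ in which each germ is a nontrivial successor of the preceding one.*

## 3. Weighted blowing ups.

In this chapter $v$ has residue characteristic $p>0$. Let $L$ be a finite extension of $\operatorname{Frac}A$. Let $H$ be a finite group of $A$-automorphisms of $L$ preserving $v$, acting trivially on $T$.

### 3.1. Presentations.

**Definition 3.1 (Presentation).** A *presentation* of $L$ consists of a chart $S$ of a subfield $K$ with $[L:K]=p^n$, an element $\mu\in\Lambda_+$, and elements $\zeta_1,\dots,\zeta_n\in L[T^\Lambda]$ generating $L[T^\Gamma]$ over $K[T^\Gamma]$. These must satisfy three conditions.

1. $p\in T^{(p-1)\mu}S$.
2. Each $\zeta_i$ is a root of a polynomial
$$h_i=W^p+T^{(p-1)\mu}Wq_i(W)+g_i\in S[W],\qquad \deg q_i\le p-2,$$
with $v(h_i'(\zeta_i))=(p-1)\mu$.
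3. The localization $B$ of $S[\zeta]$ at the center of $v$ is $H$-stable.

The ring $S$ need not be $H$-stable.

**Theorem 3.2.** *If $L$ has a presentation, it has an $H$-stable chart containing $B$.*

The ring $S[\zeta]$ is free over $S$ on the monomials in $\zeta$ with exponents less than $p$. If $\mu>0$, the stratum $O$ of $S$ has characteristic $p$, and
$$B=S[\zeta],\qquad B/(x)=O[W_1,\dots,W_n]/(W_i^p+\bar g_i).$$

Refining $S$ preserves a presentation. So does the *translation* $\zeta\mapsto\zeta-\psi$ with $\psi\in S^n$, which replaces $g_i$ by
$$g_i+\psi_i^p+T^{(p-1)\mu}\psi_iq_i(\psi_i).\tag{3.1}$$
Suppose that $s,\mu-s\in\Lambda_+$ and that $T^{ps}$ divides $g$. Then *scaling by $s$* replaces $(\zeta,g,\mu)$ by $(\zeta/T^s,\,g/T^{ps},\,\mu-s)$. This preserves conditions 1 and 2.

**Lemma 3.3.** *A presentation can be replaced by one whose ring contains $B$, and for which $\mu=0$ or $\bar g\not\equiv0$.*

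*Proof.* Assume $\mu>0$. Among all translations, choose one maximizing $s\le\mu$, subject to $ps\in\Lambda_+$ and
$$g_i\in(T^\gamma:\gamma\in\Lambda_+,\ \gamma\ge ps)\quad\text{for all }i.$$
The maximum exists by (2.1). Write $g=T^{ps}e$ modulo the monomials $T^\gamma$ with $\gamma>ps$.

Suppose that $s<\mu$ and $\bar e=-\bar\Psi^p$. Maximality gives $\bar\Psi\neq0$. Comparing grades gives $s\in\Lambda$, hence $s\in\Lambda_+$. By (3.1), translation by $T^s\Psi$ increases $s$, a contradiction. So refining and scaling by $s$ gives $\mu=0$ or $\bar g\not\equiv0$.

It remains to check stability. After refining, consider the ideal $I$ of those $u\in B$ for which $u/T^s$ is integral over $B$. It contains $T^s$ and the $\zeta_i$. Since $S$ is normal, $I=(T^s,\zeta)$. This ideal is $H$-stable, and the new ring is the localization of $B[I/T^s]$. ∎

### 3.2. Invariance of the weights.

**Lemma 3.4.** *Let $g$ be a prepared germ with $\omega\ge1$. Give $y,z,W_i$ the weights $1,\delta,N/p$. Every graded automorphism of $O[W]/(W_i^p+g_i)$ sends each of these elements into the ideal generated by the monomials of at least its weight. The same holds for $g_0$ at the origin of $F[Y,Z]$.*

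*Proof.* Only properties of the initial form will be used, so the argument covers $g_0$ too. Pass to the completed ordinary localizations $\hat O=\kappa[[y,z]]$ and $\Sigma=\hat O[[W]]$. Let $w$ be the monomial valuation on $\Sigma$ with the given weights, and put $E_i=W_i^p+g_i$.

Lift the images of $y,z,W$ under the inverse automorphism to $y',z',W'\in\Sigma$. These are parameters, because the $E_i$ have order at least two. Give them the same weights, defining a valuation $w'$. The ideals $J=\{w\ge N\}$ and $J'=\{w'\ge N\}$ have equal colength. The automorphism identifies $\Sigma/J$ with $\Sigma/(J'+(E))$. Therefore
$$w'(E_i)\ge N.$$
We must show that $w'\ge w$. It suffices to prove $w'(y)\ge1$ and $w'(z)\ge\delta$, for then $w'(g)\ge N$ and $w'(W_i)\ge N/p$.

*Case 1: $\epsilon<p$.* Here $a=0$ and $N/p<\delta$. A derivation lowers $w'$ by at most $\delta$. So the partial derivatives of $g$ of order $b-1$ have $w'\ge\delta$.

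If $\delta=1$, these derivatives generate the maximal ideal of $\hat O$, and we are done. For $d=2$ this uses that $G$ is not of the form $c\ell^b$.

If $\delta>1$, some component of $\partial_z^{b-1}g$ can replace $z$ without changing $w$. Thus $w'(z)\ge\delta$. If $N\ge p$, the least weight is $1$, so $w'(y)\ge1$.

Suppose that $\delta>1$ and $N<p$. We may take $z'=z$ without changing $w'$. Then $\partial_y$ kills $z'$, so it lowers $w'$ by at most $1$. By (2.4), $g_0$ contains a monomial $Y^iZ^j$ with $j<b$ and $1<i<p$. A component of $\partial_y^{i-1}\partial_z^jg$ has $w'\ge1$, and together with $z$ it generates the maximal ideal of $\hat O$. Hence $w'(y)\ge1$.

*Case 2: $\epsilon\ge p$.* Now $N/p\ge\delta$, so the least weight is $1$. We need only exclude that $\delta>1$ and $k:=w'(z)<\delta$. In that situation $z$ has order $k$ on the curve $C=\{z'=W'=0\}$. Moreover, $g|_C$ is a $p$-th power modulo terms of order $\ge N$.

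In type III, (2.3) shows that $g|_C$ has order $bk<N$. Its leading coefficient is $c$ times a nonzero $p$-th power, and so is not a $p$-th power. This is a contradiction.

In types I and II, $p\nmid\epsilon$, so $\epsilon>p$. In $R=\Sigma/(W')$, the $E_i$ have order at least $\epsilon$. Hence $W_i\in\mathfrak m_R^2$, and $\hat O\to R$ is an isomorphism. So $w'$ induces a valuation on $\hat O$ with weights $(1,\delta)$, for which some representative of $g$ has value $\ge N$.

In type I this gives $w'(\partial_zg)\ge(b-1)\delta$, whereas (2.3) gives $w'(\partial_zg)=(b-1)k$.

In type II, $G$ is divisible by both $Z^b$ and $Z'^b$. So $z'$ is tangent to $z$. Thus $k\ge2$, and $y$ has order one on $C$. Then $g|_C$ has order $1+bk<N$, which is prime to $p$. This is again a contradiction. ∎

### 3.3. The blowing up.

**Proposition 3.5.** *Consider a presentation with $\mu>0$, whose germ $\bar g\not\equiv0$ has $\omega\ge1$. There is a presentation whose ring contains $B$, and for which either $\mu=0$ or the germ is a nontrivial successor of $\bar g$.*

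*Proof. Step 1: the weights.* Prepare $\bar g$. If $d=2$ and the slope is infinite, take $\delta$ so large that $p\mu/N$ is less than every positive value on $S$. Translate so that $\bar g$ is the chosen representative.

Consider lifts $y,z\in S$ of the chosen parameters, and further translations by vectors $\psi$ with entries in $(x)$. Let $w_t$ give $x_i,y,z$ the weights $\gamma_i,t,t\delta$. Take the largest $t$ such that
$$t\le v(y),\qquad t\delta\le v(z),\qquad tN\le p\mu,\qquad w_t(g)\ge tN.\tag{3.2}$$
The last condition says that $t\le\gamma/(N-i-j\delta)$ for each monomial $T^\gamma y^iz^j$ of $g$ with $i+j\delta<N$. All these monomials have $\gamma>0$. So $t$ is a positive element of $\Gamma$. By (2.1), it takes finitely many values as $y,z,\psi$ vary. Fix $y,z,\psi$ maximizing $t$.

*Step 2: the new chart.* For $\tau\in\Gamma$ with $0<\tau\le t$, put
$$Y=y/T^\tau,\qquad Z=z/T^{\tau\delta}.$$
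Refine $S$ so that the finitely many nonnegative exponents needed below are available. Let $S_\tau$ be the localization of $S[Y,Z]$ at the center of $v$.

Let $F=F_S$, and let $P$ be the kernel of $F[Y,Z]\to\operatorname{gr}K$. Then $S_\tau/(x)$ is a quotient of $F[Y,Z]_P$. Since $\operatorname{gr}K$ is integral over $F$, the prime $P$ has a finite residue extension and is generated by $d$ elements. Hence $S_\tau$ is a chart. By dimension, its stratum is $F[Y,Z]_P$.

Scale by $\tau N/p$, and call the resulting ring $B_\tau$. If $\tau<t$, then $P=(Y,Z)$ and the new $\bar g$ is $g_0$. If $\tau=t$, the new $\bar g$ is a polynomial $f=g_0+(\text{terms of lower weight})$. This is a successor: for infinite slope, our choice of $\delta$ gives $t<v(y)$, so $Y\in P$.

*Step 3: the successor is nontrivial if $tN<p\mu$.* Suppose that
$$P=(Y-\alpha,Z-\phi),\qquad f+\Psi^p=g_0(Y-\alpha,Z-\phi),\qquad\deg\phi<\delta.$$
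All terms of $\Psi$ have weight less than $N/p$. Return to $S$ as it was before refining, lift the coefficients, and put
$$y^*=y-\alpha T^t,\qquad z^*=z-\sum\phi_iT^{t(\delta-i)}y^i,\qquad \psi^*=\sum\Psi_{ij}T^{t(N/p-i-j\delta)}y^iz^j.$$
The exponents of $T$ that occur are positive. They lie in $\Lambda$, by comparison of grades. If $r=1$, they therefore lie in $\Lambda_+$.

The same holds if $r=2$, where $d=1$ and $\phi$ is constant. Indeed, $f^\natural=T^{tb}f(z/T^t)$ has entries in $F[T^{\Lambda_+}][z]$. Applying $\partial_z$ if $p\nmid b$, or a suitable derivation of $F$ if $p\mid b$, gives a nonzero constant multiple of $(z-\phi T^t)^\omega$. So $\omega t\in\Lambda_+$ if $\phi\ne0$, and then $t\in\Lambda_+$. It follows that $c(z-\phi T^t)^b-f^\natural$ has exponents in $\Lambda_+$. These are $p$ times the exponents of $\psi^*$, which therefore also lie in $\Lambda_+$.

Thus $y^*,z^*,\psi^*$ are allowed in Step 1. We have $v(y^*)>t$ and $v(z^*)>t\delta$. The valuation $w_t$ is also monomial in $x,y^*,z^*$. Since $tN<p\mu$, the last term of (3.1) has weight greater than $tN$. So the part of weight $tN$ of the translated $g$ is $g_0(y^*,z^*)$, which does not involve $T$. Hence (3.2) holds for a larger $t$, a contradiction.

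*Step 4: $B_t$ is $H$-stable.* Let $\nu$ give $y,z,\zeta_i$ the weights $1,\delta,N/p$. For $\sigma\in H$ and $u\in\{y,z,\zeta_i\}$, write $\sigma u$ as a finite sum of terms $cT^\gamma M$. Here $c$ is a unit of $S$, the monomials $T^\gamma M$ are distinct, and $M$ is a monomial in $y,z,\zeta$ whose exponents in $\zeta$ are less than $p$.

Call a term *low* if $\nu(M)<\nu(u)$. By Lemma 3.4, every low term has $\gamma>0$. Let $\tau$ be the minimum of $t$ and of the numbers $\gamma/(\nu(u)-\nu(M))$, over all low terms for all $\sigma$ and $u$. Then $\sigma(u/T^{\tau\nu(u)})\in B_\tau$, so $B_\tau$ is $H$-stable.

Suppose that $\tau<t$. Then $H$ acts on
$$B_\tau/(x)=F[Y,Z]_{(Y,Z)}[W]/(W_i^p+g_{0,i}).$$
A low term attaining the minimum survives in the image of $\sigma(u/T^{\tau\nu(u)})$. The relations have weight $N\ge\nu(u)$ and cannot cancel it. This contradicts Lemma 3.4 for $g_0$. Hence $\tau=t$. ∎

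*Proof of Theorem 3.2.* Use induction on $n$. If $n=0$, take $B=S$. If $\mu=0$, then $B$ is étale over $S$, so it is a chart.

Otherwise apply Lemma 3.3, and then Proposition 3.5 repeatedly. By Theorem 2.5, we reach $\mu=0$ or $\omega=0$. In the latter case, after translating and renumbering, $O[W]/(W^p+\bar g_1)$ is regular. So $S[\zeta_1]$ is a chart. Over it, $\zeta_2,\dots,\zeta_n$ form a presentation with the same ring $B$. ∎

## 4. From charts to Resolution.

A *modification* is a proper birational morphism of integral schemes. It is a *resolution* if its source is regular. A blowing up is *$U$-admissible* if its center misses the open set $U$. Compositions of $U$-admissible blowing ups are again such, and a modification that is an isomorphism over $U$ is dominated by one [St, Tags 080B, 081T].

The following three results are used without proof.

**Proposition 4.1 (Cossart–Jannsen–Saito)** [CJS, Theorems 0.1 and 0.3].

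1. *A reduced excellent scheme of dimension at most two is made regular by finitely many blowing ups with centers in the successive singular loci.*
2. *Let $D$ be a reduced divisor on a regular excellent scheme of dimension at most three. Finitely many blowing ups with regular centers over $\operatorname{Sing}D$ turn its preimage into a strict normal crossings divisor.*

**Proposition 4.2 (Zariski, Abhyankar)** [St, Tag 0C5R]. *A resolution of the spectrum of a two-dimensional regular local ring is a composition of blowing ups of closed points.*

**Proposition 4.3 (Novacoski–Spivakovsky)** [NS, Theorem 1.1]. *Consider a class of Noetherian local domains closed under quotients by primes and under taking local rings of finitely generated birational extensions. If local uniformization holds for the rank one valuations centered on its members, it holds for all valuations centered on its members.*

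### 4.1. Principalization and patching.

Until the proof of Proposition 4.9, schemes are integral, separated, excellent and of dimension at most three. A *regular tower* over a regular scheme is a finite sequence of blowing ups with regular centers of codimension at least two.

**Lemma 4.4.** *A regular tower over an open subset $V$ of a regular scheme $Y$ extends to a regular tower over $Y$. Its centers lie over the closures of the images of the given centers.*

*Proof.* The closure of each center has dimension at most one. Make it regular by blowing up closed points not over $V$, and then blow it up. ∎

The next lemma is Néron's smoothening argument.

**Lemma 4.5.** *Let $U\subset Y$ be a regular open set on which an ideal $I$ is trivial. Let $C\subset Y$ be closed, of dimension at most one, with generic points in $U$. After finitely many blowing ups of closed points not over $U$, the scheme is regular and $I$ is invertible along the strict transform of $C$.*

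*Proof.* First make $C$ regular at its finitely many points outside $U$. At such a point, let $R$ be the local ring, $\mathfrak p$ the ideal of $C$, and $t$ a lift of a uniformizer of $R/\mathfrak p$. After $k$ further point blowing ups along $C$, the local ring $R_k$ has maximal ideal $(t,\mathfrak p_k)$, where $\mathfrak p_k=t^{-k}\mathfrak pR_k$.

The module $\mathfrak p/\mathfrak p^2$ has rank $e=\operatorname{ht}\mathfrak p$. So $\mathfrak p$ is generated by $e$ elements, together with elements $q$ satisfying $t^mq\in\mathfrak p^2$ for some $m$. For $k\ge m$ we have $q/t^k\in\mathfrak p_k^2$. By Nakayama's lemma, $\mathfrak p_k$ has $e$ generators, so $R_k$ is regular.

Finally, if $I$ has image $(t^j)$ in $R/\mathfrak p$, then $IR_k=(t^j)$ for $k>j$. ∎

The following result is known; see [CP1] and [CPS]. I derive it from Proposition 4.1.

**Proposition 4.6 (Principalization).** *Let $I\ne0$ be an ideal on a regular scheme $Y$. Some regular tower with centers over $V(I)$ makes $I$ invertible, with strict normal crossings support.*

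*Proof.* It suffices to make $I$ invertible over each member of a finite affine covering in turn, and then to apply Proposition 4.1(2). So let $V$ be an open subset of the current model on which $I=(f_1,\dots,f_k)$, with all $f_i\neq0$.

Put $D=V(f_1\cdots f_k)_{\rm red}\subset V$, and let $C$ be the closure of $\operatorname{Sing}D\setminus V(I)$. By Lemma 4.5, we may assume that $I$ is invertible along $C$.

On $V\setminus C$ we have $\operatorname{Sing}D\subset V(I)$. There, Proposition 4.1(2) makes the $f_i$ monomial. The usual combinatorial procedure [Go] then makes $I$ invertible, by blowing up intersections of two components of the divisor. All these centers lie over $\operatorname{Sing}D$. Extend the tower by Lemma 4.4. ∎

In particular, a blowing up of a scheme that has a resolution also has one. Also, a regular local model can be enlarged to one containing any given finite set of elements of value $\ge0$. At the same time, finitely many nonzero elements of the field can be made units times Laurent monomials in regular parameters.

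**Lemma 4.7.** *Let $Y\to X$ be a modification and $V\subset X$ a normal open set.*

1. *A $\operatorname{Reg}Y$-admissible blowing up makes $Y$ regular over all points of $V$ of codimension at most two.*
2. *Assume that $Y$ has this property and that $V$ is regular. Let $C\subset V$ be a proper closed subset of $X$. Let $\Phi\subset V\setminus C$ be the locus where $Y\to X$ is not an isomorphism. There is a modification $Y'\to X$ which agrees with $Y$ near $X\setminus V$, is regular over $V$, and is an isomorphism over $V\setminus\overline\Phi$.*

*Proof.* (1) The image of $\operatorname{Sing}Y$ has codimension at least two in $V$. At each of its finitely many points $\eta$ of codimension two in $V$, resolve $Y\times_X\operatorname{Spec}\mathcal O_\eta$ by Proposition 4.1(1). Blow up the schematic closure of the center.

(2) Apply Proposition 4.2 at the points of $\Phi$ of codimension two, and spread out. We obtain a finite set $\Sigma\subset\Phi$ of points of codimension three, such that $Y$ is a regular tower over $V\setminus(C\cup\Sigma)$ with centers over $\Phi$. The points of $\Sigma$ are closed in $X$. Extend the tower to $V$ by Lemma 4.4, and glue it to the restriction of $Y$ over $X\setminus(C\cup\Sigma)$. ∎

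**Proposition 4.8 (Patching).**

1. *If every valuation centered on $X$ has a local uniformization, then $X$ has a resolution.*
2. *If $X$ has a resolution, it has one which is a $\operatorname{Reg}X$-admissible blowing up.*

*Proof.* (1) For a modification $Y$, let $\mathcal R(Y)$ be the set of valuations with regular center on $Y$. These open sets cover the quasi-compact Zariski–Riemann space of $X$. It therefore suffices, given $Y_1$ and $Y_2$, to find $Y$ with
$$\mathcal R(Y)\supset\mathcal R(Y_1)\cup\mathcal R(Y_2).$$

Choose an ideal $\mathfrak a$ on $X$ whose blowing up dominates $Y_1$. Principalize it on $\operatorname{Reg}Y_2$, extend that blowing up to $Y_2$, and blow up $\mathfrak a$. Now $Y_2$ dominates $Y_1$, and $\mathcal R(Y_2)$ has not decreased. Apply both parts of Lemma 4.7 to $Y_2\to Y_1$, with $V=\operatorname{Reg}Y_1$ and $C=\emptyset$.

(2) Let $Y\to X$ be a resolution, and put $U=\operatorname{Reg}X$. Let $C$ be the closure of the locus in $U$ where it is not an isomorphism. Lemma 4.5 gives a $U$-admissible blowing up $X_1$ which is regular along the strict transform $C_1$ of $C$.

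Principalize its center on $Y$. This gives a resolution of $X_1$ which is an isomorphism over $U\setminus C_1$. Lemma 4.7(2), with $V=\operatorname{Reg}X_1$ and the closed set $C_1$, now gives a resolution $Y'\to X$ which is an isomorphism over $U$.

Dominate $Y'$ by a $U$-admissible blowing up $X_2=\operatorname{Bl}_{\mathfrak a}X$. Principalize $\mathfrak a$ on $Y'$ by a $U$-admissible blowing up $Y''=\operatorname{Bl}_{\mathfrak b}Y'$. Then $Y''\to Y'$ factors through $X_2$, so $Y''=\operatorname{Bl}_{\mathfrak b}X_2$. Thus $Y''\to X$ is a $U$-admissible blowing up. ∎

**Proposition 4.9.** *Theorem 1.1 follows from Theorem 1.2.*

*Proof.* Let $A$ be a complete local domain of dimension three. Consider the class consisting of the excellent local domains of dimension at most two, and the local rings of finitely generated birational extensions of $A$.

A rank one valuation centered on a member of this class either satisfies the hypotheses of Theorem 1.2, or has a model of dimension at most two, by the dimension formula. It is uniformized by Theorem 1.2 and Proposition 4.6 in the first case, and by Proposition 4.1(1) in the second. By Propositions 4.3 and 4.8(1), $\operatorname{Spec}A$ has a resolution.

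Now let $X$ be as in Theorem 1.1. Normalization is finite and is an isomorphism over $\operatorname{Reg}X$. So, for properties 1 and 2, we may assume $X$ normal and integral. Its completed local rings are then normal domains. Hence $X$ is universally catenary [Ma, Theorem 31.6], and so excellent.

Lemma 4.7(1) gives a $\operatorname{Reg}X$-admissible blowing up $X_1$ whose singular locus lies over finitely many closed points of codimension three. For such a point $x$, the scheme
$$X_1\times_X\operatorname{Spec}\hat{\mathcal O}_{X,x}$$
is a blowing up of $\operatorname{Spec}\hat{\mathcal O}_{X,x}$, so it has a resolution. By excellence, its singular locus lies in the closed fiber. By Proposition 4.8(2), it is resolved by blowing up an ideal containing a power of $\mathfrak m_x$.

These ideals descend to $X_1$. Blowing them up gives a regular scheme, by faithful flatness. This proves properties 1 and 2, with a projective morphism. For property 3, apply Proposition 4.6 to the preimage of the original singular locus. ∎

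### 4.2. Charts and regular models.

Return to the notation of 2.2.

**Lemma 4.10.** *Let $K$ be uniformizable. Let $K'/K$ be Galois with group $H$ preserving $v$, and assume that $[\operatorname{gr}K':\operatorname{gr}K]=[K':K]$. Every finite set of homogeneous elements of $K'[T^\Gamma]$ of value $\ge0$ lies in an $H$-stable chart of $K'$.*

*Proof.* Suppose first that $K'=K$. Enlarge the given set $\{aT^\gamma\}$ so that the values $v(a)$ span $\Gamma$. Take a regular local model $R$, with residue field $\kappa$ and parameters $u_1,u_2,u_3$, in which each $a$ is a unit times a Laurent monomial.

Choose $\Lambda_+$ containing the $v(u_i)$ and the $v(a)+\gamma$. Put $U_i=u_iT^{-v(u_i)}$. The localization $S$ of $R[T^{\Lambda_+},U]$ contains the given elements.

The ring $S/(x)$ is a quotient of $\kappa[U]_{\mathfrak p}$ for a homogeneous prime $\mathfrak p$. The residues of the $U_i$ have transcendence degree $r$ over $\kappa$. So $\mathfrak p$ has height $d$, and is generated by $d$ elements after localization. Hence $S$ is a chart.

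In general, lift a basis of $\operatorname{gr}K'$ over $\operatorname{gr}K$ to homogeneous elements $b_1=1,b_2,\dots$ of value zero. Every homogeneous element of value $\ge0$ has coordinates of value $\ge0$ in this basis.

Take a chart $S$ of $K$ containing the coordinates of the given elements, of the $b_ib_j$, and of the $\sigma b_i$ for $\sigma\in H$. Refine it so that $\Lambda$ contains the grades of the $b_i$. Then $S'=\bigoplus Sb_i$ is an $H$-stable ring. Its quotient by $\mathfrak m_SS'$ is a graded subring of $\operatorname{gr}K'$, finite over $F_S$, and so is a graded field. Thus $S'$ is a chart. ∎

**Lemma 4.11.** *If $L$ has an $H$-stable chart $S$, and $H$ acts faithfully on $F_S$, then $L^H$ is uniformizable.*

*Proof.* By finiteness of invariants, $S^H$ is a graded model of $L^H$. The inertia group of $\mathfrak m_S$ is trivial, so $S^H\to S$ is étale there [Ra, chapter X]. Hence $S^H$ is regular, with parameters $u_1,u_2,u_3$.

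The grades of its homogeneous units form a subgroup $\Lambda_0$ of finite index in $\Lambda$. Let $M\subset\mathbb Z^3$ be the lattice of those $m$ for which $u^m$ has grade in $\Lambda_0$. Choose units $e_m$, multiplicatively in $m$, such that $\chi^m=e_mu^m$ has grade zero.

The part $R_0$ of grade zero of $S^H$ is a local model. By monomial expansion, its maximal ideal is generated by the $\chi^m$ with $0\ne m\in M\cap\mathbb N^3$. A regular subdivision of the dual cone gives a basis $m_1,m_2,m_3$ of $M$, with $v(\chi^{m_i})\ge0$, whose $\mathbb N$-span contains $M\cap\mathbb N^3$.

Let $R$ be the localization of $R_0[\chi^{m_1},\chi^{m_2},\chi^{m_3}]$ at the center of $v$. Suppose that $k$ of the three generators have positive value. Modulo these, $R$ is a local ring of a quotient of a polynomial ring in $3-k$ variables over a field. So $\mathfrak m_R$ has three generators, and $R$ is regular. ∎

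**Lemma 4.12.** *Let $L_1/L$ be a finite extension inside the henselization of $L$. Then $L_1$ is uniformizable if and only if $L$ is.*

*Proof.* The valuation ring of $L_1$ is local-étale over that of $L$, with the same residue field. It is obtained by adjoining a root of positive value of a monic polynomial $q$, with $v(q(0))>0$ and $v(q'(0))=0$, and localizing [Ra].

For a normal local model $R$ of $L$ containing the coefficients of $q$, the same construction gives a normal local model $R^e$ of $L_1$. It is étale over $R$ and has the same completion. If $L$ is uniformizable, take $R$ regular; then $R^e$ is regular.

For the converse, fix such an $R$, with maximal ideal $\mathfrak m$. Let $R_1\supset R^e$ be a regular local model of $L_1$. It is a localization of $R^e[a_1/b,\dots,a_k/b]$, with $a_i,b\in R^e$.

We may arrange that $\mathfrak m^j\subset bR_1$ for some $j$. Indeed, choose $j$ with $jv(\mathfrak m)\ge v(b)$, and principalize $(b,\mathfrak m^j)$ by Proposition 4.6. The ideal blown up contains a power of $b$. So, in the local ring at the new center of $v$, the new denominators divide powers of $b$, and $b$ divides $\mathfrak m^j$. Replace $R_1$ by this ring and $b$ by a common denominator, and increase $j$.

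Choose $a_i',b'\in R$ congruent to $a_i,b$ modulo $\mathfrak m^{j+2}R^e$. Then $a_i'/b'$ lies in $L\cap R_1$ and is congruent to $a_i/b$ modulo $\mathfrak m_{R_1}^2$.

Let $R'$ be the normalization of $R[a_i'/b']$, localized at the center of $v$. The map $R'\to R_1/\mathfrak m_{R_1}^2$ is surjective. So $R'^e\subset R_1$ is birational and unramified. By Zariski's Main Theorem it is an equality. Hence $R'$ is regular. ∎

### 4.3. Ramification and proof of Theorem 1.2.

Let $L=\operatorname{Frac}A$. The ring $A$ is finite over a complete regular local subring, with separable extension of fraction fields. This is Cohen's theorem if $\operatorname{char}L=0$, and the Cohen–Gabber theorem [ILO, Exposé VI, 2.1.1] otherwise. Use this subring as the base ring in 2.2, and let $K$ be its fraction field. It suffices to show that $L$ is uniformizable, since a regular local model is normal and so contains $A$.

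Let $M/K$ be a finite Galois extension containing $L$. In mixed characteristic, let it also contain the $p$-th roots of unity. By Lemma 4.12, we may replace $K$ by the decomposition field of $v$, and $L$ by its compositum with that field. Then $K$ is uniformizable, and $\operatorname{Gal}(M/K)$ preserves $v$.

Let $P$ be the ramification group, that is, the kernel of the action on $\operatorname{gr}M$. It is a normal $p$-subgroup, and is trivial in residue characteristic zero. The extension $M^P/K$ has trivial ramification group. Any Galois extension whose group preserves $v$ and whose ramification group is trivial satisfies the degree hypothesis of Lemma 4.10. For these facts see [ZS, VI, §12].

Put $G_L=\operatorname{Gal}(M/L)$, $P_L=P\cap G_L$ and $H=G_L/P_L$. Define
$$P_0=P,\qquad P_{i+1}=P_L\,[P_i,P_i]\,P_i^p .$$
These groups are normalized by $G_L$, and each $P_i/P_{i+1}$ is elementary abelian. The sequence reaches $P_L$, because $[P_i,P_i]P_i^p$ is the Frattini subgroup of $P_i$. Put
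$$K_i'=M^{P_i},\qquad K_i=M^{G_LP_i}.$$
Then $K_i'/K_i$ is Galois with group $H$, which acts faithfully on $\operatorname{gr}K_i'$. The last field $K_i$ is $L$.

Lemma 4.10, applied to $K_0'/K$, gives a stable chart of $K_0'$ on whose residue ring $H$ acts faithfully. By Lemma 4.11, $K_0$ is uniformizable.

Assume that $K_i$ is uniformizable. We construct a presentation of $K_{i+1}'$ over $K_i'$.

*Equal characteristic.* Choose independent Artin–Schreier generators, with $\xi_j^p-\xi_j=e_j\in K_i'$. For $\sigma\in H$, the element $\sigma\xi_j$ is an $\mathbb F_p$-linear combination of the $\xi_l$, plus some $b_{\sigma j}\in K_i'$. Take $\mu>0$ so large that all $T^{p\mu}e_j$ and $T^\mu b_{\sigma j}$ have value $\ge0$. Put
$$\zeta_j=T^\mu\xi_j,\qquad h_j=W^p-T^{(p-1)\mu}W-T^{p\mu}e_j .$$

*Mixed characteristic.* The field $K_i'$ contains the $p$-th roots of unity, since a $p$-group acts trivially on them. Choose independent Kummer generators $\xi_j$, and put
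$$\mu=\frac{v(p)}{p-1},\qquad \zeta_j=\xi_jT^{-v(\xi_j)},\qquad h_j=W^p-\zeta_j^p .$$
Each $\sigma\zeta_j$ is a monomial in the $\zeta_l$, times an element of $K_i'[T^\Gamma]$ of value zero.

In either case, Lemma 4.10 and refinement give an $H$-stable chart $S$ of $K_i'$ containing all these coefficients and $pT^{-(p-1)\mu}$. We may require that $\mu\in\Lambda_+$, that $\Lambda$ contains the grades of the $\zeta_j$, and that $H$ acts faithfully on $F_S$. Then $S[\zeta]$ is $H$-stable, so we have a presentation.

By Theorem 3.2 and Lemma 4.11, $K_{i+1}$ is uniformizable. Induction on $i$ proves Theorem 1.2. ∎

## 5. Proof of the Termination Theorem.

Let $g$ be a prepared germ with $\omega\ge1$, and let $g'$ be a nontrivial successor, given by $f$ and $P$. Write $\epsilon',\omega',G'$ for its invariants.

The *basic derivations* of $F[Y,Z]$ are $\partial_Y$, $\partial_Z$, and the grade-preserving derivations of $F$, acting on coefficients. They do not raise degrees. A polynomial killed by all of them is a $p$-th power.

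### 5.1. The differential order, rational points.

There is a basic derivation $D$, and a component $Q$ of $Df$, with the following property.

- If $\delta=1$, then $Q$ has total degree $\omega$. This follows from the definition of $\omega$.
- If $\delta>1$, then $Q$ has degree $\omega$ in $Z$, with constant leading coefficient, and its terms have weight at most $\omega\delta$. By (2.3), take $D=\partial_Z$ in type I, $D=\partial_Y$ in type II, and $D$ with $Dc\ne0$ in type III.

By (2.2), $Q\in P^{\omega'}$.

If $d=1$, it follows that $\omega'\le\omega$, with equality only if $P=(Z-\phi)$ for some $\phi\in F$. In that case $\epsilon'\le\epsilon$, and equality would make the successor trivial. So $(\omega,\epsilon)$ decreases lexicographically, which proves the theorem for $d=1$. From now on $d=2$.

**Lemma 5.1.** *We have $\omega'\le\omega$. If equality holds, then $P=(\pi(Y),Z-\phi(Y))$ with $\pi$ monic, after possibly exchanging $Y$ and $Z$ when $\delta=1$.*

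*Proof.* Write $P=(\pi(Y),\rho(Y,Z))$, with $\pi$ monic of degree $k$ and $\rho$ monic of degree $l$ in $Z$. Let $j=\deg_ZQ$. Expanding $Q$ in powers of $\rho$ shows that its leading coefficient in $Z$ has $\pi$-order at least $\omega'-\lfloor j/l\rfloor$. That coefficient has degree at most $\omega-j$. Hence
$$k(\omega'-\lfloor j/l\rfloor)\le\omega-j .$$
This gives $\omega'\le\omega$. If equality holds and $l>1$, then $j=0$ and $k=1$. In that case $\delta=1$, and we exchange the variables. ∎

It now suffices to exclude infinite sequences with constant $\omega$. Assume from now on that $\omega'=\omega$, and put $k=\deg\pi$. If $k\ge2$, then $\delta(g)$ is finite, by Definition 2.4.

**Lemma 5.2.** *If $k=1$, either $g'$ has a later type than $g$ in the order I, II, III, or it has the same type and $\delta(g')<\delta$. Consequently there are only finitely many consecutive steps with $k=1$.*

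*Proof.* Translate $P$ to the origin. This does not change the highest part $g_0$ of $f$, so $\epsilon'\le\epsilon$. If $\epsilon'<\epsilon$, the type becomes III.

Suppose that $\epsilon'=\epsilon$. If $\delta=1$, then $f\equiv G$, and the successor is trivial. So $\delta>1$, and $G'$ contains the term $cY^aZ^b$. Type III remains type III. Type II remains type II, since $G'$ contains $YZ^\omega$ but not $Z^{\omega+1}$.

Suppose that the type is unchanged and $\delta(g')\ge\delta$. Choose parameters $(y',z')$ in which a representative of $g'$ has weight at least $N$. Up to $\equiv$, the form $G'$ is divisible by $Z'^b$. Since it contains $cY^aZ^b$, the linear form $Z'$ is not proportional to $Y$.

The same valuation is therefore given by parameters $Y$ and $Z-\phi(Y)$, with $\deg\phi<\delta$. In these variables, $f$ is $g_0$ plus terms of lower weight, and those terms must form a $p$-th power. So the successor is trivial, a contradiction.

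The last assertion follows because finite slopes lie in $\frac1{b!}\mathbb N$. ∎

### 5.2. Degree counts.

If $u=Z-\phi(Y)$, adding a $p$-th power to $\sum c_j(Y)u^j$ changes only the $c_j$ with $p\mid j$, and changes them by $p$-th powers. So conditions on weights in the parameters $(\pi,u)$ can be read coefficient by coefficient.

**Lemma 5.3.**

1. *Let $c\in F[Y]$ be a $p$-th power modulo $\pi^e$. Suppose that $p\mid e$ and $\deg c<ke$, or that $k,e\ge2$ and $\deg c\le e$. Then $c$ is a $p$-th power.*
2. *Let $u=Z-\phi$ with $\deg\phi<km$. Let $R=\sum_{j\le\omega}r_jZ^j$ lie in $(u,\pi^m)^\omega$, with $r_\omega$ constant and $\deg r_j<(\omega-j)km$ for $j<\omega$. Then $R=r_\omega u^\omega$.*
3. *Suppose that $\delta(g)$ is finite, and that $\delta>1$ or $g$ has type III. Then $f\not\equiv c(Y)(Z-\phi(Y))^b$ for all polynomials $c,\phi$.*

*Proof.* (1) Let $D$ be a basic derivation. In the first case $\pi^e$ divides $Dc$, so $Dc=0$.

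In the second case $\pi^{e-1}$ divides $Dc$, and $k(e-1)\ge e$. Thus $\partial_Yc=0$. Also $Dc=0$ for all $D$, unless $e=\deg c=2$. In that event $p=2$, and the first case applies.

(2) The degree bounds persist when $R$ is expanded in $u$. The coefficient of $u^j$ is divisible by $\pi^{(\omega-j)m}$, so it vanishes for $j<\omega$.

(3) Suppose such a congruence holds. We may take $c$ to be the coefficient of $Z^b$ in $f$. Apply $\partial_Z$ in type I, $\partial_Y$ in type II, and a derivation not killing $c$ in type III. The result is a nonzero constant multiple of $(Z-\phi)^\omega$, and its terms have weight at most $\omega\delta$. So $\deg\phi\le\delta$. Taking the terms of weight $N$ contradicts (2.4). ∎

**Lemma 5.4 (Normal form).** *Suppose that $p\mid\omega$ and $f=\sum_{j\le\omega}c_jZ^j$, with*
$$\deg c_\omega\le1,\qquad \deg c_j\le(\omega-j)km\quad(j<\omega).$$
*Let $\lambda_j$ be the coefficient of $Y^{(\omega-j)km}$ in $c_j$. Suppose that $f$ is congruent to a vector with entries in $(Z-\phi,\pi^m)^\omega$. Then*
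$$f\equiv c_\omega u^\omega+\sum_{j<\omega}\lambda_j\pi^{(\omega-j)m}u^j,$$
*where $u=Z-\phi_0$ and $\phi_0$ is the remainder of $\phi$ modulo $\pi^m$.*

*Proof.* Expand $f$ in $u$. For $i>j$, the contribution of $c_iZ^i$ to the coefficient of $u^j$ has degree less than $(\omega-j)km$. This is clear for $i<\omega$. For $i=\omega$, the degree is at most $1+(\omega-j)(km-1)$, and the contribution vanishes when $j=\omega-1$.

So the coefficient of $u^j$ differs from $\lambda_j\pi^{(\omega-j)m}$ by a polynomial of degree less than $(\omega-j)km$. If $p\nmid j$, this difference is divisible by $\pi^{(\omega-j)m}$ and so is zero. If $p\mid j$, it is a $p$-th power by Lemma 5.3(1). ∎

Call a germ *narrow* if some representative has entries in $(z^b)+\mathfrak m^{\omega+2}$, for some parameter $z$. Then its slope exceeds $1$, and
$$Dg_i\in(z^\omega)+\mathfrak m^{\omega+1}\quad\text{for every derivation }D\text{ and every }i.\tag{5.1}$$
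In types I and II, a germ is narrow exactly when its slope exceeds $1$. A germ of type III which is not narrow has $\delta\le2$. If moreover $\delta=2$, then $Y^2Z^{\omega-1}$ occurs in $g_0$.

**Lemma 5.5.** *If a germ in a sequence with constant $\omega$ is not narrow, every step from that germ on has $k=1$.*

*Proof. Case 1: $\epsilon=\omega+1$, so $\delta=1$.* The components of $\partial_YG$ and $\partial_ZG$ are not all multiples of the $\omega$-th power of one linear form. Indeed, suppose they are multiples of $Z^\omega$. Inspecting monomials gives $p\nmid\omega+1$ and
$$G=cYZ^\omega+c'Z^{\omega+1},$$
with $c=0$ unless $p\mid\omega$. This would give $\delta(g)>1$.

If $k\ge2$, Lemma 5.3(2) with $m=1$ shows that all components of $\partial_Yf$ and $\partial_Zf$ are multiples of one power $u^\omega$. Their parts of degree $\omega$ contradict the preceding paragraph. So $k=1$.

Translate $P$ to the origin. Then $f\equiv G+G_1$, where $G_1\in F[Y^p,Z^p]^n$ is homogeneous of degree $\omega$. Hence $f$ and $G$ have the same partial derivatives. By (5.1), $g'$ is not narrow.

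*Case 2: $g$ has type III, and either is not narrow or has $\delta<2$.* Suppose that $k\ge2$, and apply Lemma 5.4 with $m=1$. If $\delta<k$, all $\lambda_j$ vanish, contrary to Lemma 5.3(3). If $\delta=k=2$, then $\lambda_{\omega-1}\ne0$. So $\partial_Zf$ has order $\omega-1$, contrary to (2.2).

Thus $k=1$. By Lemma 5.2, $g'$ has type III and slope less than $2$, so case 2 applies again. ∎

### 5.3. Narrow germs, the end.

Assume that $g$ and $g'$ are both narrow. The polynomial $Q$ of 5.1 has degree $\omega$ in $Z$ and constant leading coefficient. So its initial form at $P$ is not divisible by that of $\pi$. By (5.1), the distinguished parameter of $g'$ is transverse to $\pi$.

The tangent line of this parameter is determined by $G'$. Hence the valuation of any preparation of $g'$ can be defined by parameters
$$(\pi,\ z'=Z-\phi(Y)).$$

**Lemma 5.6.** *If $g'$ has type I, then $g$ has type I and $\delta(g')<\delta$.*

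*Proof.* A narrow germ of type I has a term $z'^{\omega+1}$, with $p\nmid\omega+1$. This is impossible if $\deg_Zf=\omega$. So $g$ has type I. By Lemma 5.2, we may assume $k\ge2$.

Suppose that $\delta(g')\ge\delta$. Let $w'$ give $\pi,z'$ the weights $1,\delta$, with $z'$ chosen so that a representative of $g'$ has weight at least $b\delta$. Then $w'(Q)\ge\omega\delta$.

Put $m=\lfloor\delta\rfloor$, so that $km>\delta$. Reduce $\phi$ modulo $\pi^m$, obtaining $u=Z-\phi_0$. Lemma 5.3(2) shows that $Q$ is a constant multiple of $u^\omega$. Therefore $\deg\phi_0\le\delta$ and $w'(u)\ge\delta$. So we may take $z'=u$.

Write $f=\sum c_ju^j$. For $j<b$, put $e=\lceil(b-j)\delta\rceil\ge2$. Then $\deg c_j\le e$. If $p\nmid j$, then $\pi^e$ divides $c_j$, so $c_j=0$. If $p\mid j$, then $c_j$ is a $p$-th power by Lemma 5.3(1). Thus $f\equiv c_bu^b$, contrary to Lemma 5.3(3). ∎

It remains to treat types II and III, where $p\mid\omega$. Call an integer $\beta\ge2$ a *bound* for $f$ if, after some substitution $Z\mapsto Z+\phi_1(Y)$ and up to $\equiv$, we have $f=\sum_{j\le\omega}c_jZ^j$ with
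$$\deg c_\omega\le1,\qquad \deg c_j\le(\omega-j)\beta\quad(0<j<\omega),\qquad \deg c_0<\omega\beta.$$
Every large integer is a bound.

**Lemma 5.7.** *Let $g$ and $g'$ be narrow, of types II or III, with $\delta(g)$ finite. Let $\beta$ be a bound for $f$, and let $f'$ define a successor of $g'$. Then $\delta(g')$ is finite, and:*

1. *if $k=1$, then $\beta$ is a bound for $f'$;*
2. *if $k\ge2$, then $\beta\ge3$, and $\lfloor\beta/2\rfloor+1$ is a bound for $f'$.*

*Proof.* Suppose that $km\ge\beta$, and that $f$ is congruent to a vector with entries in $(z',\pi^m)^\omega$. Lemma 5.4 gives
$$f\equiv c_\omega u^\omega+\Theta,\qquad \Theta=\sum_{0<j<\omega}\lambda_j\pi^{(\omega-j)m}u^j.\tag{5.2}$$
By Lemma 5.3(3), $\Theta\not\equiv0$. In particular $km=\beta$.

Suppose first that $k\ge2$ and $\beta=2$. Then (5.2) holds with $m=1$. Applying (2.2) to $\partial_Zf$ gives $\lambda_j=0$ for $p\nmid j$. So some derivation $D$ of $F$ has $D\lambda_j\neq0$ for some $j$, and
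$$Df=(Dc_\omega)u^\omega+\sum_{0<j<\omega}(D\lambda_j)\pi^{\omega-j}u^j .$$
Let $U$ be the initial form of $u$. Some component of $Df$ has an initial form of degree $\omega$ which is divisible by $U$ but not by $U^\omega$. This contradicts (5.1) for $g'$.

In the remaining cases, put $m=\beta$ if $k=1$, and $m=\lfloor\beta/2\rfloor+1$ if $k\ge2$. Consider the condition
$$g'\text{ has type III and }\delta(g')<m,\quad\text{or}\quad g'\text{ has type II and }\delta(g')<m-\tfrac1\omega.\tag{5.3}$$
If it holds, $m$ is a bound for $f'$. Indeed, the coefficient of $Z^j$ in $f'$ has degree at most $a'+(\omega-j)\delta(g')$, where $a'=0$ in type III and $a'=1$ in type II.

Suppose that (5.3) fails. Take $z'$ from the preparation of $g'$; if the slope is infinite, use a preparation with weight greater than $m$. Every monomial $\pi^iz'^j$ of the prepared representative with $j<\omega$ then has $i\ge(\omega-j)m$. So (5.2) holds. This forces $km=\beta$, hence $k=1$.

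Give $\pi,u$ the weights $1,m$. By (5.2), the part of $f$ of weight $\omega m$ is, up to $\equiv$,
$$\Phi=\bar c_\omega u^\omega+\Theta,$$
where $\bar c_\omega$ is the residue of $c_\omega$ modulo $\pi$. It has no term in $\pi^{\omega m}$.

If $g'$ has type II, the only monomial of weight $\omega m$ allowed in its prepared representative is $\pi^{\omega m}$. This gives $\Theta\equiv0$, a contradiction.

If $g'$ has type III and $\delta(g')>m$, then $\Phi\equiv\bar c_\omega(u-s\pi^m)^\omega$ for some $s\in F$, and $\bar c_\omega\not\equiv0$. The coefficient of $\pi^{\omega m}$ forces $s=0$. Again $\Theta\equiv0$, a contradiction.

So $g'$ has type III and slope $m$. The highest part of $f'$ is then $\Phi$, up to $\equiv$ and a triangular change of variables. Since $u$ divides $\Phi$, the integer $m$ is a bound for $f'$. ∎

*Proof of Theorem 2.5.* Suppose that there is an infinite sequence. By Lemma 5.1, we may assume that $\omega$ is constant. By Lemma 5.2, infinitely many steps have $k\ge2$. By Lemma 5.5, all the germs are therefore narrow. By Lemma 5.6, they eventually all have type II or III.

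Start at a later step with $k\ge2$, where the slope is finite, and choose a bound. By Lemma 5.7, the bound persists at each step with $k=1$, and can be strictly lowered at each step with $k\ge2$. A positive integer cannot be lowered infinitely often. ∎

This completes the proofs of Theorems 3.2, 1.2 and 1.1.
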